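\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\RR}{\mathbb R}
\newcommand{\TT}{\mathbb T}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\C}{\mathcal C}
\newcommand{\cT}{\mathcal T}
\newcommand{\eps}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\p}{\partial}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title{Blow-up from smooth data for a Smoluchowski equation\\ coupled with Navier-Stokes equations in 2D}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that a nonlinear Smoluchowski equation coupled with the Navier-Stokes equations in a planar channel with slip walls can blow up in finite time, from $C^\infty$ data and without any force, once the viscous stress of the particles is retained. This happens at arbitrarily low concentration, provided some of the particles lack mirror symmetry. The proof combines a hyperbolic flow at the wall, in the spirit of \cite{KS}, with an amplification estimate across scales.
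\end{abstract}

\section{Introduction}

At the kinetic level, a suspension of small rigid particles is described by a fluid velocity $v(t,x)$ and a distribution $f(t,x,m)$ over a compact manifold $M$ of configurations \cite{DE}. The fluid carries the particles and turns them. They also rotate at random and interact through a mean field, so that $f$ solves a nonlinear Smoluchowski equation. In return, the particles exert two stresses. The elastic stress is a moment of $f$ and is bounded a priori. The viscous stress arises because a rigid body cannot deform with the flow \cite{Bat,Du}. It is proportional to the rate of strain, with a coefficient which is a moment of $f$. It is the larger of the two in fast flows, and it is often omitted in the regularity theory.

Without the viscous stress, smooth solutions are global. This was shown in \cite{Co,OT} for the coupling with the Stokes equations and in \cite{CFTZ} for a time averaged coupling. Constantin and Masmoudi \cite{CM} proved it for the Navier-Stokes equations in the plane, for a general manifold $M$ and a general mean field. Further proofs and growth bounds are in \cite{CS,MZZ}. All these arguments rest on the boundedness of the stress.

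With the viscous stress, Lions and Masmoudi \cite{LM} constructed global weak solutions for rods. Zhang and Zhang \cite{ZZ} obtained local solutions, and global ones for small data, when the viscous stress parameter is small. La \cite{La} proved global regularity in 2D for all data, provided the particles diffuse in $x$. The viscous stress is dissipative, and in a dilute suspension it is a small perturbation of the solvent stress. One might therefore expect that no diffusion in $x$ is needed. We show that this is false for general particle shapes. We are not aware of a previously published singularity, from $C^\infty$ data and without force, in a dissipative two dimensional model of this kind.

The geometry, a hyperbolic point on a wall at the intersection with a symmetry axis, is that of Luo and Hou \cite{LH} and of Kiselev and \v Sver\'ak \cite{KS}. As in \cite{KRYZ}, the singularity is detected by a front which reaches this point in finite time. The source of the growth is different. The strain aligns the particles, and aligned chiral particles exert a shear stress on the wall. The resulting flow tilts all the particles, and the tilt makes the strain grow like $|x|^{-\kappa}$, with $\kappa$ of the order of the square of the concentration. This is a singularity of the type found by Meyers \cite{Me} for elliptic equations with discontinuous coefficients. We compute it by a differential equation in the radius, as in \cite{MM}. Here the coefficient is smooth at first, and the flow itself makes it discontinuous.

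\subsection{The model}

Let $\TT=\RR/2\pi\ZZ$ and $\Omega=\TT\times(0,\pi)$. We take $M=J\times(\RR/\pi\ZZ)$, where $J$ is a finite set of species, and we write $m=(j,\theta)$ and $f=(f_j)$. We identify a symmetric trace-free matrix $S$ with $S_{11}+iS_{12}$. The strain and the vorticity are
\[
D=\p_1v_1+\tfrac i2(\p_1v_2+\p_2v_1),\qquad \omega=\p_1v_2-\p_2v_1 .
\]
The system is
\begin{equation}\label{NS}
\left\{\begin{array}{ll}
\p_tv+v\cdot\nabla v-\nu\Delta v+\nabla p=\nabla\cdot(\tau+\sigma),\quad \nabla\cdot v=0&\text{in }\Omega,\\[3pt]
\p_tf+v\cdot\nabla f+\p_\theta(Gf)-\lambda\p_\theta^2f=0&\text{in }\Omega\times M,\\[3pt]
v_2=0,\qquad (2\nu D+\tau+\sigma)_{12}=0&\text{on }\p\Omega,
\end{array}\right.
\end{equation}
with $\nu>0$ and $\lambda\ge0$. As in \cite{CM}, $G=\p_\theta U+W$ and
\[
U=\int_MK(m,m')f(m')\,dm',\qquad \tau=\int_M\gamma^{(1)}f+\iint_{M\times M}\gamma^{(2)}f\otimes f,
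\]
where the kernels are smooth. The rotation rate and the viscous stress are
\begin{equation}\label{visc}
W_j=\frac\omega2+\beta_j\Im(De^{-2i\theta}),\qquad
\sigma=2\eta\sum_j\int\big(\alpha_jD+\mu_je^{4i\theta}\bar D\big)f_j\,d\theta .
\end{equation}
These are the general linear laws for a rigid, centrally symmetric planar body (see \cite{Br,Bat}). The number $\eta$ measures the concentration. We assume that
\begin{equation}\label{ass}
0<\beta_j\le1,\qquad |\mu_j|\le\alpha_j,\qquad \Re\mu_j>0 .
\end{equation}
The second condition says that $\sigma$ is dissipative. For instance, if $K=0$ and $\tau$ is a positive multiple of $\sum\beta_j\int e^{2i\theta}f_j$, the free energy decreases.

We also assume that the mirror image of each species is present. Thus there is an involution $j\mapsto j^*$ with $\alpha_{j^*}=\alpha_j$, $\beta_{j^*}=\beta_j$ and $\mu_{j^*}=\bar\mu_j$, and the map $(j,\theta)\mapsto(j^*,-\theta)$ preserves $K$ and conjugates $\gamma^{(1)}$ and $\gamma^{(2)}$. We call $j$ \emph{chiral} if $\Im\mu_j\ne0$.

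The rods of the Doi model have $\beta=1$ and $\alpha=\mu$. For a chiral example, take two thin rods joined rigidly at their centers, with directions $\theta+\varphi_k$ and weights $w_k$ proportional to the cubes of their lengths, $w_1+w_2=1$. Choose the body axis so that $\beta=\sum w_ke^{2i\varphi_k}>0$. In resistive force theory $\dot\theta$ minimizes the dissipation
\[
\sum_kw_k\Big[\big(\Re De^{-2i(\theta+\varphi_k)}\big)^2+2\big(\tfrac\omega2+\Im De^{-2i(\theta+\varphi_k)}-\dot\theta\big)^2\Big].
\]
This gives \eqref{visc} with $\alpha=\frac32-\beta^2$ and $\mu=\beta^2-\frac12\sum w_ke^{4i\varphi_k}$. A rod with a short oblique cross-bar satisfies \eqref{ass} and is chiral.

\subsection{Statement of the result}

\begin{theo}\label{main}
Assume that some species is chiral, and fix proportions $\bar\rho_j=\bar\rho_{j^*}>0$ with $\sum\bar\rho_j=1$. There is $\eta_0>0$ such that, for every $0<\eta<\eta_0$, the system \eqref{NS} has a solution
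\[
v\in C^\infty([0,T^*)\times\bar\Omega),\qquad 0\le f\in C^\infty([0,T^*)\times\bar\Omega\times M),
\]
with $\int(f_j+f_{j^*})\,d\theta\equiv2\bar\rho_j$, such that $T^*<\infty$ and
\[
\limsup_{t\to T^*}\|\nabla v(t)\|_{L^\infty}=\infty .
\]
It is the only smooth solution with its initial data, and $T^*$ can be taken arbitrarily small.
\end{theo}

In particular, the theorem applies to a sufficiently dilute suspension of ordinary rods containing any prescribed positive fraction of chiral particles. The initial velocity is large. We do not settle the case where all the particles are mirror symmetric, since the constant $\kappa_0$ below then vanishes. The slip wall is also essential to the proof, which says nothing about no-slip walls or the whole plane.

\subsection{Preliminaries}

The sums $\int(f_j+f_{j^*})\,d\theta$ are transported, so they remain constant. Hence the terms $\alpha_jD$ only add a constant to the viscosity. We change the unit of time so that the total viscosity is $1$. This multiplies $\eta$, $\lambda$ and the kernels by factors which are bounded above and below. What remains of $\sigma$ is $2\eta\mu_f\bar D$, where
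\[
\mu_f=\sum_j\mu_j\int e^{4i\theta}f_j\,d\theta .
\]

Under a reflection $x_k\mapsto-x_k$, we let $v_k$ change sign, we conjugate stresses, and we replace $f_j(\theta)$ by $f_{j^*}(-\theta)$. We consider solutions which are invariant under the reflection in $x_1$, and we extend them to $\TT^2$ by the reflection in $x_2$. We call them \emph{symmetric}. The boundary conditions say exactly that the momentum equation holds on $\TT^2$ in the sense of distributions. Note that $\Im\mu_f$ may jump across the wall. We denote the polar angle by $\phi$, and functions given in the first quadrant are extended by the two reflections.

For $z=(t,x)$ we set $Q_h(z)=(t-h^2,t]\times B(x,h)$ and $Q_h^+=Q_h\cap\{x_2>0\}$. We write $g_Q$ for the mean of $g$ on $Q$, and $\|g\|_{q,Q}=((|g|^q)_Q)^{1/q}$. For a stress $g$, let
\[
w=\int_{-\infty}^te^{(t-s)\Delta}\,\mathbb P\,\nabla\cdot g(s)\,ds,\qquad \cT g=\nabla w,
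\]
where $\mathbb P$ is the Leray projector.

\begin{lem}\label{lin}
Let $2\le q<\infty$, $Q=Q_h(z)$ and $\Sigma=\sum_{k\ge0}2^{-k}\|g\|_{q,Q_{2^kh}(z)}<\infty$. Then $\cT g$ is defined on $Q$ up to a constant, and
\begin{equation}\label{osc}
\|\cT g-(\cT g)_Q\|_{q,Q}\le C\Sigma .
\end{equation}
If $q>4$ and $|x'-x|\le h$, then
\begin{equation}\label{vel}
|w(t,x')-w(t,x)-(\cT g)_Q(x'-x)|\le Ch\Sigma .
\end{equation}
\end{lem}

\begin{proof}
We use three classical facts \cite{LR}. The operator $\cT$ is bounded on $L^q$. Its kernel $\mathcal K$ vanishes for $t<0$, and $|\p_t^i\nabla^j\mathcal K|\le C(\sqrt t+|x|)^{-4-2i-j}$ for $t>0$. The kernel of $g\mapsto w$ is bounded by $C(\sqrt t+|x|)^{-3}$.

For the part of $g$ in $Q_{4h}(z)$, we apply the $L^q$ bound, and H\"older's inequality for \eqref{vel}. On the shell $S_k=Q_{2^{k+1}h}\setminus Q_{2^kh}$, $k\ge2$, we have for $z_1,z_2\in Q$
\[
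\|\mathcal K(z_1-\cdot)-\mathcal K(z_2-\cdot)\|_{L^2(S_k)}\le C2^{-k}|S_k|^{-1/2}.
\]
This includes the jump of $\mathcal K$ at time zero, which affects a fraction $C4^{-k}$ of the shell. So the rest of $g$ contributes to $\cT g$ a function whose oscillation on $Q$ is at most $C\Sigma$.
\end{proof}

If $g$ is periodic, $w$ and $\cT g$ have zero mean on $\TT^2$. The lemma then gives, for $q>8$,
\begin{equation}\label{glob}
\sup_z\|\cT g\|_{q,Q_1(z)}+\sup_t\|w(t)\|_{C^{1/2}}\le C\sup_z\|g\|_{q,Q_1(z)} .
\end{equation}
We also obtain a Schauder estimate at a single point, in the manner of \cite{Ca}.

\begin{cor}\label{sch}
Let $x_2\ge0$, $0<\gamma<1$ and $g=g_1+g_2$, with $g_1$ symmetric. Assume that $\|g_1-g_1(z)\|_{q,Q^+_h(z)}\le Hh^\gamma$ for all $h$, and that $|g_2(s,y)-g_2(s,x)|\le H|y-x|^\gamma$ for $s\le t$. Then $\|\cT g-\cT g(z)\|_{q,Q^+_h(z)}\le CHh^\gamma$ for all $h$. Values on the wall are taken from above.
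\end{cor}

\begin{proof}
A stress depending only on time produces no flow. The reflected extension of the constant $g_1(z)$ produces the shear $w_1=-\Im g_1(z)|x_2|$, whose gradient is constant for $x_2>0$. After subtracting these two, $\Sigma\le CHh^\gamma$. We apply \eqref{osc} and sum over dyadic radii.
\end{proof}

Near the origin we fix $t$ and a radius $r\le 1$, and we set
\[
[g]_q=\sup_{k\ge0}2^{-k/q}\|g\|_{q,Q_{2^kr}(t,0)},\qquad
\langle g\rangle=\iint\Phi\Big(\frac{t-s}{r^2},\frac yr\Big)g(s,y)\frac{ds\,dy}{r^4}.
\]
Here $\Phi\ge0$ is smooth, radial in $y$, supported in $(0,1)\times B(0,1)$, and of integral $1$. The norm $[\cdot]_q$ increases with $q$, and $[g_1g_2]_2\le[g_1]_4[g_2]_4$. Summing \eqref{osc} over the radii $2^kr$, we get
\begin{equation}\label{key}
[\cT g-\langle\cT g\rangle]_q+|r\p_r\langle\cT g\rangle|\le C_q[g]_q .
\end{equation}
For a symmetric velocity, $\langle\nabla v\rangle=a(t,r)E$, where $E=\operatorname{diag}(-1,1)$. The number $a=-\langle\Re D\rangle$ is the strain at scale $r$.

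Finally, we define the profile of the tilt. For $0\le\phi<\pi/2$, let
\[
F_j(\phi)=-1-\beta_j+\tfrac2\pi(2\phi+\beta_j\sin2\phi),\qquad
\Theta_j(\phi)=\int_0^\infty e^{-2\beta_js}F_j\big(\arctan(e^{-2s}\tan\phi)\big)ds .
\]
Then $\Theta_j$ is smooth and bounded, $|\Theta_j'|\le C/\cos\phi$, and
\begin{equation}\label{Theta}
\sin2\phi\;\Theta_j'+2\beta_j\Theta_j=F_j .
\end{equation}
Since $\beta_j\le1$, both $F_j$ and $\Theta_j$ are strictly increasing. Hence $I_j=\int_0^{\pi/2}\Theta_je^{4i\phi}d\phi$ satisfies
\[
\Im I_j=\int_0^{\pi/4}\big(\Theta_j(\phi)-\Theta_j(\phi+\tfrac\pi4)\big)\sin4\phi\,d\phi<0 .
\]
Let $j_0$ be chiral. We put $\rho_j=\bar\rho_j$, except that a small amount of $j_0$ is exchanged with $j_0^*$. We set $\mu=\sum\rho_j\mu_j$, $b=\Im\mu$ and
\begin{equation}\label{kappa}
\kappa_0=\frac{8b^2}{3\pi^2}+\frac{16b}\pi\sum_j\rho_j\Im(\bar\mu_jI_j)
=\frac{16b}{\pi}\sum_j\bar\rho_j\Re\mu_j\Im I_j+O(b^2).
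\end{equation}
We fix the exchange so that $b$ is negative and small. Then $\kappa_0>0$.

\section{An amplification estimate}

In this section we show that the strain grows toward small scales as long as the particles stay close to the profile $\Theta_j$. We begin by describing the solution. With $\beta=\min\beta_j$, set
\[
\gamma_0=\frac\beta{1000},\quad \eps=\frac{\gamma_0}{16},\quad q_0=\frac{20}\eps,\quad
A=\eta^{-3},\quad \delta=\eta^4,\quad \delta'=\eta^{6\eps},\quad L_0=\eta^{q_0},\quad \kappa=\frac{\kappa_0\eta^2}2 .
\]
We take $\eta$ small, and then a radius $R_0$ small depending on $\eta$. Constants $C$ do not depend on $\eta$ or $R_0$, nor on the function $\zeta$ below.

To obtain data which satisfy all the compatibility conditions, we start from a steady state and switch the dynamics on. Let $\zeta(t)\in[0,1]$ be smooth, with $\zeta=0$ for $t\le0$ and $\zeta=1$ for $t\ge t_0$, where $t_0\le R_0^\kappa$. Let $V=(-\sin x_1\cos x_2,\cos x_1\sin x_2)$. We consider symmetric solutions of
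\begin{equation}\label{S}
\left\{\begin{array}{l}
\p_tv-\Delta v+\nabla p=\nabla\cdot g+2A(1-\zeta)V,\qquad g=2\eta\mu_f\bar D+\tau-\zeta\,v\otimes v,\\[3pt]
\p_tf+\zeta\big(v\cdot\nabla f+\p_\theta(Gf)-\lambda\p_\theta^2f\big)=0,
\end{array}\right.
\end{equation}
which are independent of time for $t\le0$. For $t\ge t_0$ this is \eqref{NS}. We have $v=v^\circ+w$, where $\nabla w=\cT g$, $v^\circ=Ay(t)V$, $y'+2y=2(1-\zeta)$, and $y=1$ for $t\le0$.

We define an inner radius $R(t)$ and an outer radius $L(t)$ by
\[
R^\kappa=R_0^\kappa-\frac{A\kappa}8\int_0^t\zeta,\qquad L=L_0\exp\Big(-4A\int_0^t\zeta\Big).
\]
Thus $\dot R=-\frac A8\zeta R^{1-\kappa}$, and $R$ vanishes at a time $T\le2R_0^\kappa$. This time is as small as we wish in terms of $\eta$. We shall control the solution only in the two space-time regions
\[
\C=\{x_2\ge0,\ R+\delta x_2<x_1<L\},\qquad \C'=\{x_2\ge0,\ R/\delta+\delta'x_2<x_1<\delta L\}.
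\]
In $\C$ we set $d=\min(x_1-R-\delta x_2,\,L-x_1)$. Then $d\le x_1$, and $d\ge x_1/2$ in $\C'$.

Write $\theta=\frac\pi2+\vt$. Let $\varphi\le\eta^{-2}$ be a smooth even probability density supported in $[-\eta^2,\eta^2]$. Let $\chi:[0,\pi]^2\to[0,1]$ be smooth, equal to $1$ on $\C\cap\{t=0\}$, and equal to $0$ near $x_1=0$ and $x_1=\pi$. For $t\le0$ we take
\begin{equation}\label{data}
f_{0,j}=\big(\bar\rho_j+\chi(\rho_j-\bar\rho_j)\big)\,\varphi\big(\vt-\eta b\chi\Theta_j(\phi)\big),
\end{equation}
extended symmetrically. This is smooth on $\bar\Omega\times M$. The velocity $v_0$ solves the corresponding steady linear problem, which is coercive and elliptic, so $v_0\in C^\infty(\bar\Omega)$.

Let $\|\cdot\|_*$ be the norm dual to that of $C^1(M)$, and let $f^\sharp_j$ be the point mass $\rho_j$ placed at $\vt=\eta b\Theta_j(\phi)$. The first two of our three hypotheses are
\begin{equation}\label{H1}
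\|f-f^\sharp\|_*\le\eta^{1-2\eps}\ \text{ in }\C,\qquad \|f-f^\sharp\|_*\le\eta^{1+\eps}\ \text{ in }\C' .
\end{equation}

\begin{theo}\label{amp}
Assume that the solution is smooth and satisfies \eqref{H1} up to a time $t_*<T$. Then, for $t\le t_*$ and $R(t)\le r\le L_0$,
\begin{gather}
a(t,r)\ge\tfrac12Ar^{-\kappa},\label{low}\\
[\nabla v-aE]_{q_0}+[g]_{q_0}+|r\p_ra|\le C\eta a .\label{rough}
\end{gather}
Moreover $\|v(t)\|_{C^{1/2}}\le CA$, and $a\le2A$ for $\delta^3L_0\le r\le L_0$. If $R/\delta\le r\le\delta L$, then
\begin{equation}\label{first}
[\nabla v-aE-\eta ab\,\Gamma]_2\le C\eta^{2-2\eps}a,
\end{equation}
where $\Gamma(\phi)$ is the velocity gradient with strain $i-\frac2\pi e^{2i\phi}$ and vorticity $-2+\frac8\pi\phi$.
\end{theo}

We need the following computation, which we prove at the end of the section.

\begin{lem}\label{hom}
We have $\cT(-2\mu)=b\Gamma$ up to a constant, and $\langle\Gamma\rangle=0$. If $g=g(\phi)$ is bounded and symmetric, the strain $D$ of $\cT g$ satisfies
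\begin{equation}\label{stack}
-r\p_r\langle\Re D\rangle=\frac2\pi\int_0^{\pi/2}\Re\big(g(\phi)e^{-4i\phi}\big)\,d\phi .
\end{equation}
\end{lem}

\begin{proof}[Proof of Theorem \ref{amp}]
Let $N=\sup\|v\|_{C^{1/2}}+\sup\|\nabla v\|_{q_0,Q_1}$, taken up to time $t$. By \eqref{glob}, $N\le C(A+\eta N+T^{1/q_0}N^2)$, and the last term is absent for $t\le0$. By continuity, $N\le CA$. Since $v(t,0)=0$, it follows that for every $h$
\[
\|\zeta v\otimes v\|_{q_0,Q_h(t,0)}\le CA^2\min(h,1)\min(1,T/h^2)^{1/q_0}\le1 .
\]
Hence $[g-2\eta\mu_f\bar D]_{q_0}\le C$. The smooth field $v^\circ$ contributes at most $CAr^{1/q}$ to the left side of \eqref{key}. Absorbing the term $C\eta[\nabla v-aE]_q$, we find for $q=2$ and $q=q_0$
\begin{equation}\label{r0}
[\nabla v-aE]_q+|r\p_ra|\le C\big(\eta|a|+1+Ar^{1/q}\big).
\end{equation}
Let $a^\circ=A(1+O(T+r^2))$ be the strain of $v^\circ$. Then $|r\p_r(a-a^\circ)|\le C[g]_2\le C\eta(|a|+A)$, and $|a-a^\circ|\le C\eta A$ at $r=1$ by \eqref{glob}. Therefore
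\begin{equation}\label{outer}
|a-A|\le CA\,\eta\log(1/\eta)\qquad\text{for }\delta^3L_0\le r\le L_0 .
\end{equation}
From now on $r\le L_0$, and we assume that $a\ge A/4$. This assumption is recovered from \eqref{low} by continuity in $r$. Then \eqref{r0} gives \eqref{rough}.

Let us expand to first order. As $|\dot R|\le A$, we have $R(t-h^2)\le R(t)+\delta^2h$ for $h\le L_0$. Let $R/\delta\le r\le\delta L$. If $r\le h\le L/2$, the complement of $\C$ and of its mirror images fills a fraction at most $C\delta$ of $Q_h(t,0)$. For larger $h$, the weight in $[\cdot]_4$ is at most $C\delta^{1/4}$. Since $\delta^{1/4}=\eta$, \eqref{H1} gives
\[
[\mu_f-\mu]_4\le C\eta^{1-2\eps}.
\]
Together with \eqref{rough}, this yields $[g+2\eta a\mu]_2\le C\eta^{2-2\eps}a$, where $a=a(t,r)$ is treated as a constant. Now \eqref{first} follows from \eqref{key} and Lemma \ref{hom}.

Next we expand to second order, for $R/\delta^2\le r\le\delta^2L$. The complement of $\C'$ and of its images fills a fraction at most $C\delta'$ of $Q_h(t,0)$ for $r\le h\le\delta L/2$. So $\mu'=4i\eta b\sum\rho_j\mu_j\Theta_j$ satisfies
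\[
[\mu_f-\mu-\mu']_2\le C\big(\eta^{1+\eps}+\eta^{1-2\eps}\delta'^{1/2}+\delta^{1/2}\big)\le C\eta^{1+\eps}.
\]
We write
\[
\mu_f\bar D=-a\mu+\mu(\bar D+a)-a(\mu_f-\mu)+(\mu_f-\mu)(\bar D+a).
\]
We use \eqref{first} in the second term. The last term is $O(\eta^{2-2\eps}a)$ in $[\cdot]_2$. We obtain
\[
[g+2\eta a\mu-2\eta^2ab\,g_2]_2\le C\eta^{2+\eps}a,\qquad
g_2=\mu\Big(-i-\frac2\pi e^{-2i\phi}\Big)-4i\sum_j\rho_j\mu_j\Theta_j .
\]
A constant contributes nothing to \eqref{stack}. Since $\int_0^{\pi/2}e^{-6i\phi}d\phi=1/(3i)$,
\[
\int_0^{\pi/2}\Re(g_2e^{-4i\phi})\,d\phi=-\frac{2b}{3\pi}-4\sum_j\rho_j\Im(\bar\mu_jI_j).
\]
By \eqref{key}, \eqref{stack} and \eqref{kappa}, we conclude that
\[
r\p_ra=-\kappa_0\eta^2a+O(\eta^{2+\eps}a)\le-\kappa a .
\]
We integrate this inward from $r=\delta^2L$, starting from \eqref{outer}. On the remaining range $R\le r\le R/\delta^2$, \eqref{rough} shows that $a$ changes by a factor $1+O(\eta\log\frac1\eta)$. As any fixed power of $\eta^\kappa$ is close to $1$, this proves \eqref{low}.
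\end{proof}

\begin{proof}[Proof of Lemma \ref{hom}]
For time independent stresses, $\cT$ is the steady Stokes operator. In the first quadrant, let $\psi=-x_2^2+\frac2\pi|x|^2\phi$. The field $(-\p_2\psi,\p_1\psi)$ has gradient $\Gamma$, and its vorticity is harmonic. On both axes $\psi=0$ and $\Im D=1$, so the tangential stress of $b$ times this field cancels that of $-2\mu$. Hence the reflected field solves the steady equation in the plane. Its gradient is bounded, and by Liouville's theorem it agrees with $\cT(-2\mu)$ up to a constant. We have $\langle\Gamma\rangle=0$ because $\cos2\phi$ has zero mean.

For the second statement, the Fourier transform gives $D=\frac14(\mathcal S\bar g-g)$. Here $\mathcal S$ has symbol $(k_1+ik_2)^4/|k|^4$ and kernel $\mathrm{p.v.}\,\frac2\pi e^{4i\phi}|x|^{-2}$. By scaling,
\[
\langle D\rangle=\frac{\log(1/r)}{2\pi}\int_0^{2\pi}e^{4i\phi}\bar g\,d\phi+\text{const},
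\]
and \eqref{stack} follows by symmetry.
\end{proof}

\section{Propagation of the alignment}

To follow individual particles we need pointwise bounds on $\nabla v$, and hence some regularity of $f$. Our third hypothesis is that, for $z=(t,x)\in\C$, $h\le d(z)/4$ and $z'\in\overline{Q^+_h(z)}$,
\begin{equation}\label{H3}
\|f(z)-f(z')\|_*\le H\,(h/d)^\gamma\qquad\text{for both }(\gamma,H)=(\gamma_0,1)\text{ and }(\tfrac14,x_1^{-8}).
\end{equation}
Such points $z'$ lie in $\C$, since $|\dot R|\le A$. The second, crude, bound serves to handle the rare particles which are thrown onto the unstable orientation.

\begin{theo}\label{prop}
If the solution is smooth and satisfies \eqref{H1} and \eqref{H3} up to a time $t_*<T$, then it satisfies them with the right sides divided by $2$.
\end{theo}

In this section $a$ stands for $a(t,x_1)$ at the point considered. By Theorem \ref{amp}, $r\,a(t,r)$ increases with $r$, and $a\le2Ax_1^{-1/4}$. We start with the velocity.

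\begin{lem}\label{flow}
For $z\in\C$, all $h>0$ and both pairs $(\gamma,H)$,
\begin{gather}
|v_1+ax_1|\le C\eta^{1-\eps}ax_1,\qquad |v_2-ax_2|\le C\eta^{1-\eps}a|x|,\label{f1}\\
|\nabla v(z)-aE|\le C\eta^{1-\eps}a\,(x_1/d)^{1/4},\label{f2}\\
\|\nabla v-\nabla v(z)\|_{q_0,Q_h^+(z)}\le C\eta aH\,(h/x_1)^\gamma(x_1/d)^{1/2}.\label{f3}
\end{gather}
For $z\in\C'$,
\begin{equation}\label{f4}
|\nabla v(z)-aE-\eta ab\,\Gamma(\phi)|\le C\eta^{1+2\eps}a .
\end{equation}
\end{lem}

\begin{proof}
We apply \eqref{rough} with $r=x_1$. Since $Q_h(z)\subset Q_{h+2x_1/\delta}(t,0)$ and $\delta^{-5/q_0}=\eta^{-\eps}$,
\begin{equation}\label{loc}
\|\nabla v-aE\|_{q_0,Q_h(z)}+\|g\|_{q_0,Q_h(z)}\le C\eta^{1-\eps}a\Big(\Big(\frac{x_1}h\Big)^{4/q_0}+\Big(\frac{\delta h}{x_1}\Big)^{1/q_0}\Big).
\end{equation}
We use \eqref{vel} first with $x'=(0,x_2)$ and $h=x_1$, and then with $x'=0$ and $h=|x|$. The field $v^\circ$ adds an error $CAh^2$. Since $v_1=0$ on the axis and $v=0$ at the origin, this gives \eqref{f1}.

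Let $Y=\sup_h(d/h)^\gamma\|\nabla v-\nabla v(z)\|_{q_0,Q_h^+(z)}$, which is finite. Up to a constant, \eqref{H3} holds for all $h$, because $f$ has mass $1$. We have
\[
\mu_f\bar D-(\mu_f\bar D)(z)=\mu_f\big(\bar D-\bar D(z)\big)+\big(\mu_f-\mu_f(z)\big)\bar D(z).
\]
Corollary \ref{sch}, with $g_2=-\zeta v\otimes v$, therefore gives
\[
Y\le C\eta Y+CH\big(\eta|\nabla v(z)|+1\big)+CA^2d^\gamma .
\]
Here $A^2d^\gamma\le1\le\eta a$, so $Y\le C\eta H(|\nabla v(z)|+a)$. Take $H=1$ and use
$|\nabla v(z)-aE|\le Y+\|\nabla v-aE\|_{q_0,Q_d^+(z)}$
together with \eqref{loc}. This gives \eqref{f2}, and \eqref{f3} follows.

If $z\in\C'$, then $|x|\le2x_1/\delta'$. Take $h=\eta^{1/4}x_1$. By \eqref{first}, the mean square norm of $\nabla v-aE-\eta ab\Gamma$ on $Q_h^+(z)$ is at most
\[
C\eta^{2-2\eps}a\,\delta'^{-5/2}(x_1/h)^2=C\eta^{3/2-17\eps}a .
\]
By \eqref{f3}, this function differs in mean square from its value at $z$ by at most $C\eta^{1+\gamma_0/4}a$. This proves \eqref{f4}.
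\end{proof}

Fix $z\in\C$ with $t\ge0$, and let $\dot X=\zeta v(s,X)$ with $X(t)=x$. We measure time backward by the strain
\[
\ell(s)=\int_s^t\zeta\,a(s',X_1)\,ds',\qquad \Lambda=\ell(0),
\]
and forward by $u=\Lambda-\ell$.

\begin{lem}\label{traj}
The trajectory lies in $\C$ for all $s\le t$, and in $\C'$ if $z\in\C'$. Along it,
\[
\frac{d\log X_1}{d\ell}=1+O(\eta^{1-\eps}),\qquad \frac{d\phi}{du}=\sin2\phi+O(\eta^{1-\eps}),\qquad \frac{X_1}d\le C\Big(1+\frac1\ell\Big).
\]
\end{lem}

\begin{proof}
The first two formulas are \eqref{f1}. In $\C$, \eqref{low} gives $|\dot R|\le\frac14\zeta aX_1$, and we also have $aX_1\le2AL$. By \eqref{f1}, both $X_1-R-\delta X_2$ and $L-X_1$ have time derivative at most $-\frac12\zeta aX_1$. The same holds for the two functions defining $\C'$, because $\delta^{-\kappa}$ is close to $1$. The wall is invariant. So trajectories can leave these regions but cannot enter them. Finally, $d$ increases with $\ell$ at a rate at least $X_1/2$, which gives the last bound.
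\end{proof}

In particular $\int f_j\,d\theta=\rho_j$ in $\C$. Along the trajectory, $f_j/\rho_j$ is the law of $\frac\pi2+\vt$, where
\[
d\vt=\zeta G\,ds+dB,\qquad \vt(0)=\eta b\Theta_j(\phi(0))+\vt_0 .
\]
Here $\vt_0$ has density $\varphi$, and $B$ is an independent Brownian motion with variance $2\lambda\int_0^s\zeta$. The drift is a deterministic function of $(s,\vt)$. By \eqref{f2} and Lemma \ref{traj},
\begin{equation}\label{drift}
G/a=-\beta_j\sin2\vt+e,\qquad \|e\|_{C^1_\vt}\le C\eta^{1-\eps}(1+\ell^{-1/4}).
\end{equation}
Let $S=\log(1/x_1)$, so that $\Lambda\le1.2\,S$. We put $\ell_*=\Lambda$ if $x_1\ge R_0^{100}$, and $\ell_*=S/4$ otherwise. Note that $x_1^{\beta/10}\le\eta^2$.

\begin{lem}\label{orient}
Outside an event of probability at most $x_1^{\beta/4}$, we have $|\vt|\le C\eta^{1-\eps}$ for $0\le\ell\le\ell_*$. If $z\in\C'$, we also have $|\vt(t)-\eta b\Theta_j(\phi)|\le C\eta^{1+2\eps}$ outside this event.
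\end{lem}

\begin{proof}
Call the noise \emph{quiet after $s_1$} if $|B-B(s_1)|\le\eta^2$ on $[s_1,t]$. In that case $y=\vt-(B-B(s_1))$ solves an ordinary differential equation
\[
dy/du=-\beta_j\sin2y+\tilde e(u,y),
\]
where $\|\tilde e\|_{C^1}$ has integral at most $C\eta^{1-\eps}$ on each interval of length one. If $|y|\le\pi/8$ at some time, then $|y|\le\pi/6$ afterwards. After a further strain $u'$, we have $|y|\le C\eta^{1-\eps}+Ce^{-\beta u'}|y_0|$, where $y_0$ is the starting value. The reversed equation contracts in the same way toward $\pi/2$. Hence the starting points which lie outside $\{|y|\le\pi/8\}$ after a strain $u'$ form an arc of length at most $Ce^{-\beta u'}$.

Suppose that $x_1\ge R_0^{100}$. The noise is quiet after time $0$, except with probability $C\exp(-\eta^4/CT)\le R_0^{100}$. The first claim follows.

Suppose that $x_1<R_0^{100}$. Since $X_1(0)\ge R_0$, we have $\Lambda\ge0.9\,S$. Let $s_1$ correspond to $u=\beta S/100$, and $s_2$ to $\ell=S/2$. By \eqref{low} and $X_1\le e^{-u/2}$, the variance of $B(t)-B(s_1)$ is
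\[
2\lambda\int_{\beta S/100}^\Lambda\frac{du}a\le\lambda\,x_1^{\kappa\beta/200}.
\]
So the noise is quiet after $s_1$, except with probability $x_1$. By the maximum principle, the density of $\vt(s_1)$ is at most $C\eta^{-2}e^{3\beta S/100}$. The strain between $s_1$ and $s_2$ is at least $0.39\,S$. The exceptional arc depends only on the noise after $s_1$, and is therefore independent of $\vt(s_1)$. Thus $|y(s_2)|\le\pi/8$, except with probability
\[
x_1+C\eta^{-2}x_1^{0.36\beta}\le x_1^{\beta/4}.
\]
A further strain $S/4$ brings $y$ within $C\eta^{1-\eps}$ of zero, which proves the first claim.

If $z\in\C'$, then on the same event and for $\ell\le\ell_*$, \eqref{f4} gives
\[
dy/du=-2\beta_jy+\eta bF_j(\phi)+O(\eta^{1+2\eps}).
\]
By \eqref{Theta}, Lemma \ref{traj} and the bound $|\Theta_j'|\le C/\delta'$, the function $\eta b\Theta_j(\phi)$ satisfies the same equation. The difference of the two is at most $\eta^2$ at $\ell=\ell_*$ in the first case. In the second case it is damped by the factor $e^{-\beta S/2}\le\eta^2$. This proves the second claim.
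\end{proof}

\begin{proof}[Proof of Theorem \ref{prop}]
By Lemma \ref{orient}, $\|f-f^\sharp\|_*$ is at most $C\eta^{1-\eps}$ in $\C$ and $C\eta^{1+2\eps}$ in $\C'$. This improves \eqref{H1}.

Now let $(t,x)$ and $(t,x')$ be in $\C$, and let $\xi=|x-x'|/x_1$. We claim that, for both pairs $(\gamma,H)$,
\begin{equation}\label{space}
\|f(t,x)-f(t,x')\|_*\le C\eta^{1-\eps}H\xi^\gamma .
\end{equation}
The left side is always at most $C\eta^{1-\eps}$, so we may assume $\xi<1/2$. Let $X'$ be the trajectory of $x'$ and $\xi(\ell)=|X-X'|/X_1$. Let $\ell_1$ be the first value of $\ell$ at which $\xi(\ell)=1/2$, or $\ell_1=\Lambda$ if there is none.

For $\ell\le\ell_1$, the segment $[X,X']$ lies in $\C$, and $a$ varies on it by a factor $1+O(\eta)$. As $d$ is concave, $X_1/d\le C(1+1/\ell)$ on the whole segment. By \eqref{f2} and Lemma \ref{traj},
\[
\xi(\ell)\le2\xi e^{\beta\ell/2}.
\]
We compare the values of $\nabla v$ at $X$ and $X'$ by applying \eqref{f3} on overlapping cylinders, and we use \eqref{H3} for the mean field. The two drifts then satisfy
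\begin{equation}\label{dG}
\|G-G'\|_{L^\infty_\vt}\le C\eta a\,H(\ell)\,\xi(\ell)^\gamma(1+\ell^{-1/2}),
\end{equation}
with $H(\ell)=1$ or $X_1^{-8}$. We drive the two angles $\vt$ and $\vt'$ by the same $B$ and the same $\vt_0$. If $\ell_1=\Lambda$, they differ at time $0$ by at most $C\eta\,\xi(\Lambda)$, since $|\nabla\Theta_j(\phi)|\le C/x_1$.

Consider first $\gamma=1/4$. We may assume $\xi\le x_1^{32}$, and then $\ell_1=\Lambda$. Gronwall's lemma, \eqref{drift} and $X_1\ge x_1e^{0.9\ell}$ give, for every path,
\[
|\vt-\vt'|(t)\le C\eta e^{3\Lambda}\xi(\Lambda)+C\eta\int_0^\Lambda e^{3\ell}X_1^{-8}\xi(\ell)^{1/4}(1+\ell^{-1/2})\,d\ell\le C\eta\,x_1^{-8}\xi^{1/4}.
\]
This is \eqref{space} for $\gamma=1/4$.

Consider next $\gamma=\gamma_0$. Let $\ell_2\le\ell_1$ be the largest value such that $[0,\ell_2]$ lies in the time windows given by Lemma \ref{orient} for both points. Outside the two exceptional events, both angles are $O(\eta^{1-\eps})$ on $[0,\ell_2]$, where the drift is contracting. By \eqref{dG},
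\[
|\vt-\vt'|(t)\le Ce^{-\beta\ell_2}|\vt-\vt'|(\ell_2)+C\eta\,\xi^{\gamma_0}.
\]
If $\ell_2=\Lambda$, the first term is at most $C\eta\xi$. If $\ell_2=\ell_1<\Lambda$, then $e^{-\beta\ell_2/2}\le4\xi$, and it is at most $C\eta^{1-\eps}\xi$. Otherwise $\ell_2\ge S/5$, and it is at most $Cx_1^{\beta/5}$. We add the probability of the exceptional events and use the bound already proved for $\gamma=1/4$:
\[
\|f(t,x)-f(t,x')\|_*\le C\eta^{1-\eps}\xi^{\gamma_0}+C\min\big(x_1^{\beta/5},\,x_1^{-8}\xi^{1/4}\big).
\]
Interpolating with the weights $1-4\gamma_0$ and $4\gamma_0$, we see that the minimum is at most $x_1^{\beta/10}\xi^{\gamma_0}$. This completes the proof of \eqref{space}.

It remains to compare different times. Let $z'=(t',x')$ be as in \eqref{H3}. Then $|X(t')-x|\le CAh^2\le h$ and $\ell(t')\le2Ax_1^{-1/4}h^2\le h$. By \eqref{drift} and the bound $Ch^2$ on the variance of the noise,
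\[
\|f(z)-f(t',X(t'))\|_*\le Ch^{3/4}\le CL_0^{1/2}(h/d)^{1/4}.
\]
We compare $X(t')$ with $x'$ by \eqref{space}, using $X_1(t')\ge x_1\ge d$. This gives \eqref{H3} with an additional factor $C\eta^{1-\eps}$.
\end{proof}

\section{Finite time blow-up}

We can now prove Theorem \ref{main}. Local existence is obtained by the usual method. We recall it because we need a lifespan which does not depend on $\zeta$.

\begin{lem}\label{local}
There is $t_1>0$, independent of $\zeta$, such that \eqref{S}, \eqref{data} has a symmetric solution, smooth on $\bar\Omega$, on a maximal interval $(-\infty,T^*)$ with $T^*\ge t_1$. If $T^*<\infty$, then $\nabla v$ is unbounded.
\end{lem}

\begin{proof}
Let $\|\cdot\|_t$ be the norm of the parabolic H\"older space $C^{1/4,1/2}((-\infty,t]\times\bar\Omega)$, with values in $L^1(M)$ in the case of $f$. Let $N$ be a bound for $|\nabla v|$ up to time $t$. Corollary \ref{sch}, which holds near either wall, and \eqref{glob} give
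\begin{equation}\label{apriori}
\|\nabla v\|_t\le C\big(A+\eta\|\nabla v\|_t+(1+N)\|f\|_t+N^2\big).
\end{equation}
Along trajectories, $f$ solves an equation on $M$ whose coefficients are smooth in $\theta$. Its $\theta$-derivatives are bounded in terms of $N$. Comparing two trajectories, we get
\[
\|f\|_t\le C_N\Big(1+\int_0^t\|\nabla v\|_s\,ds\Big),
\]
where $C_N$ depends on $N$, $f_0$ and an upper bound for $t$. We may also take $N=\|\nabla v_0\|_{L^\infty}+t^{1/4}\|\nabla v\|_t$.

Given $v$, we compute $f$, then $g$, and then a new velocity. By the estimates above, this map preserves a large ball for $\|\nabla v\|_t$ if $t\le t_1$, with $t_1$ independent of $\zeta$. Schauder's theorem, in a weaker H\"older norm, gives a fixed point. The same estimates and Gronwall's lemma show that $\|\nabla v\|_t$ and $\|f\|_t$ stay bounded, and that the solution continues, as long as $\nabla v$ is bounded.

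Higher regularity is standard. Derivatives in $t$ and $x_1$ preserve the boundary conditions and are estimated as in \eqref{apriori}. Normal derivatives follow from elliptic regularity, with $\p_tv$ as a source, and derivatives of $f$ follow from the differentiated kinetic equation. At each order the highest derivatives occur linearly, so Gronwall's lemma applies. No compatibility condition arises, because the solution is constant for $t\le0$.
\end{proof}

We choose $\zeta$ with $t_0<\min(t_1,R_0^\kappa)$, and we suppose that $T^*>T$. For $t\le0$, the data \eqref{data} satisfy $\|f_0-f^\sharp\|_*\le\eta^2$ in $\C$, and their Lipschitz constant for $\|\cdot\|_*$ is at most $C\eta/x_1$. So \eqref{H1} and \eqref{H3} hold there with the right sides divided by $2$. The best constants in these inequalities depend continuously on time for $t<T$, since the solution is smooth and the H\"older exponents are less than one. By Theorem \ref{prop}, they hold for all $t<T$. Theorem \ref{amp} then gives
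\[
\sup_{s\le t}\|\nabla v(s)\|_{L^\infty}\ge a(t,R(t))\ge\tfrac12A\,R(t)^{-\kappa}\longrightarrow\infty\qquad\text{as }t\to T .
\]
This contradicts $T^*>T$. Hence $t_0<T^*\le T\le2R_0^\kappa$, and $\nabla v$ is unbounded as $t\to T^*$ by Lemma \ref{local}.

On $[t_0,T^*)$ the force has disappeared and $(v,f)$ is a smooth solution of \eqref{NS}. We take $t_0$ as the initial time. The lifespan is as small as we like, since $R_0$ is. Uniqueness among smooth solutions follows from the $L^2$ estimate for the difference of two solutions, in which the viscous stress has the dissipative sign. Theorem \ref{main} is proved.

\end{document}
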